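# Large-data global well-posedness and scattering for $u_t-iu_{xx}=\partial_x(\bar u^3)$ in $L^2(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass-critical equation $u_t-iu_{xx}=\partial_x(\bar u^3)$ is globally well posed and scatters for all data in $L^2(\mathbb R)$. Previously, local well-posedness was known at positive regularity, and global well-posedness and scattering were known for small data. The proof uses a heat-flow normal form, concentration compactness, a long-time Strichartz estimate, and a new sixteen-particle Morawetz inequality.

## 1. Introduction

Grünrock [G] proved that
$$u_t-i\Delta u=\partial_j(\bar u^m)\qquad\text{on }\mathbb R^d\text{ or }\mathbb T^d$$
is locally well posed in $H^\gamma$ for $\gamma>\gamma_c=\frac d2-\frac1{m-1}$, $\gamma\ge0$. The case $d=1$, $m=3$ on the line is due to Takaoka [Tk]. In the only mass-subcritical case, $(d,m)=(1,2)$, Grünrock deduced global well-posedness from conservation of mass. Hirayama [H1, H2] reached $\gamma=\gamma_c\geq0$ on $\mathbb R^d$ and proved global well-posedness and scattering for **small** data. To my knowledge, no large-data global result was known for any $(d,m)\ne(1,2)$, even for Schwartz data.

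We remove the smallness assumption for the one-dimensional mass-critical equation
$$u_t-iu_{xx}=\partial_x(\bar u^3),\qquad x\in\mathbb R.\tag{1.1}$$
A *solution* on an interval $I$ is a distributional solution in $C(I;L^2)\cap L^6_{\rm loc}(I;L^6)$.

**Theorem 1.** For every $u_0\in L^2(\mathbb R)$, equation (1.1) has a unique global solution with $u(0)=u_0$. It has the following properties.

1. The mass is conserved, and $\|u\|_{L^6(\mathbb R^2)}\le C(\|u_0\|_{L^2})$.
2. There are $u_\pm\in L^2$ with $\|u(t)-e^{it\partial_x^2}u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
3. The map $u_0\mapsto u\in L^\infty_tL^2_x\cap L^6(\mathbb R^2)$ is Lipschitz on bounded subsets of $L^2$.
4. If $u_0\in H^\gamma$ with $\gamma>0$, then $u\in C(\mathbb R;H^\gamma)$, scattering holds in $H^\gamma$, and $\sup_t\|u(t)\|_{H^\gamma}\le C(\gamma,\|u_0\|_{L^2})\|u_0\|_{H^\gamma}$.

This also settles the corresponding case of Grünrock's second equation.

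**Corollary 2.** For every $\gamma\ge0$ and $w_0\in H^{1+\gamma}(\mathbb R)$, the equation $w_t-iw_{xx}=(\bar w_x)^3$ has a unique global solution $w\in C(\mathbb R;H^{1+\gamma})$ with $w(0)=w_0$ and $w_x\in L^6(\mathbb R^2)$. Its derivative $w_x$ scatters in $H^\gamma$.

Indeed, solve (1.1) with datum $w_0'$, and then solve the linear equation $w_t-iw_{xx}=\bar u^3\in L^2(\mathbb R^2)$. This gives $w_x=u$.

The improvement concerns $(d,m)=(1,3)$ on the line; nothing is claimed for the other cases. The large-data $L^2$ theory [HKNV] for the nonlinearity $\partial_x(|u|^2u)$ concerns a different equation and relies on complete integrability.

**Method.** The Hamiltonian of (1.1) is indefinite, and there is no Galilean symmetry. We use the minimal counterexample method in the form of [TVZ], together with a normal form in the spirit of [S]. As for gKdV [KKSV], rapidly oscillating profiles are governed by the defocusing quintic NLS.

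The strategy of combining a long-time Strichartz estimate with a frequency-localized Morawetz inequality is Dodson's [D]. Our bilinear estimate uses the identity of Planchon and Vega [PV] uniformly in translations, as in [IT]; see also [W]. The Morawetz inequality (Proposition 5.1) is new. It was suggested by the interaction inequalities of [CKSTT, CHVZ] and by Tao's monotonicity formula for gKdV [T].

**Notation.** Put $\Delta=\partial_x^2$, $L=\partial_t-i\Delta$, and $\mathcal D_{t_0}F=\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'$. The letter $s$ is always a heat time, and $f^s=e^{s\Delta}f$. The norm $\|\cdot\|_p$ is the space-time norm on the time interval under discussion.

The multiplier $P_{\le K}$ has symbol $\varphi(\xi/K)$, where $\varphi$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We write $u_{\le K}=P_{\le K}u$, $u_{>K}=P_{>K}u=u-u_{\le K}$, and $P_K=P_{\le K}-P_{\le K/2}$. The letters $K,M,N$ denote elements of $2^{\mathbb Z}$. "Spectrum" means the support of the spatial Fourier transform.

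Let $\mathcal M$ be the Hardy–Littlewood maximal operator in $x$, and set
$$gf=\Big(\int_0^\infty|\partial_xf^s|^2ds\Big)^{1/2},\qquad f^\sharp=\mathcal Mf+gf.$$
The sublinear map $f\mapsto f^\sharp$ is bounded on $L^p$ for $1<p<\infty$.

Equation (1.1) is invariant under space-time translations, the scaling $\lambda^{1/2}u(\lambda^2t,\lambda x)$, and the reflection $\bar u(-t,-x)$. The Galilean transformation $\Gamma_\xi V=e^{i(\xi x-\xi^2t)}V(t,x-2\xi t)$ commutes with $L$.

**Results used.** Besides Strichartz estimates and standard harmonic analysis, we use two theorems.

**(D)** (Dodson [D].) For every datum in $L^2(\mathbb R)$, the solution of $iV_t+V_{xx}=|V|^4V$ is global and lies in $L^6(\mathbb R^2)$.

**(P)** (Carles–Keraani [CK]; see [TVZ] for this formulation.) Every bounded sequence $f_n$ in $L^2(\mathbb R)$ has a subsequence such that, for every $l$,
$$e^{it\Delta}f_n=\sum_{j\le l}T_n^j(e^{it\Delta}\phi^j)+e^{it\Delta}r_n^l,\qquad \|f_n\|_{L^2}^2=\sum_{j\le l}\|\phi^j\|_{L^2}^2+\|r_n^l\|_{L^2}^2+o(1),$$
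and $\lim_l\limsup_n\|e^{it\Delta}r_n^l\|_6=0$. Here $T_n^j$ is $\Gamma_{\xi_n^j}$ followed by a scaling and a space-time translation. For $j\ne k$, the parameters of $(T_n^j)^{-1}T_n^k$ leave every compact set.

By absorbing convergent parameters into the profiles, we may assume for each $j$ that $\xi_n^j\equiv0$ or $|\xi_n^j|\to\infty$. Moreover,
$$\|T_n^jV\cdot T_n^kV'\|_3\to0\qquad(j\ne k;\ V,V'\in L^6).\tag{1.2}$$
It suffices to check this for $V,V'\in C_c$. In that case either the ratio of the scales degenerates, or the rescaled overlap of the supports has measure tending to zero.

## 2. Normal form and local theory

Let $X(I)$ consist of those $u\in L^6(I\times\mathbb R)$ for which $Lu=\partial_xG_u$ with $G_u\in L^2(I\times\mathbb R)$. Its norm is $\|u\|_X=\|u\|_6+\|G_u\|_2$. Put $Z=X\cap C_b(I;L^2)$. For a solution of (1.1), $\|u\|_X=\|u\|_6+\|u\|_6^3$. Define
$$D_{t_0}(u_1,u_2,u_3)=\mathcal D_{t_0}\partial_x(\bar u_1\bar u_2\bar u_3),\qquad D_{t_0}(u)=D_{t_0}(u,u,u).$$

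Let $q_s=\bar u_1^s\bar u_2^s\bar u_3^s$ and $\tilde q_s=\sum\overline{(Lu_a)^s}\,\bar u_b^s\bar u_c^s$, where the sum runs over the cyclic permutations $(a,b,c)$ of $(1,2,3)$. Then $\partial_tq_s=-i\partial_sq_s+\tilde q_s$, so
$$L(e^{s\Delta}q_s)=-i\partial_s(e^{s\Delta}q_s)+e^{s\Delta}\tilde q_s .$$
Integrating over $0<s<\tau$ gives the normal form
$$\partial_xq_0=LB+R+F,\tag{2.1}$$
$$B=-i\int_0^\tau\partial_xe^{s\Delta}q_s\,ds,\qquad R=\partial_xe^{\tau\Delta}q_\tau,\qquad F=i\int_0^\tau\partial_xe^{s\Delta}\tilde q_s\,ds.$$
For $u_j\in X$, the estimates below show that these integrals converge as distributions.

**Proposition 2.1.** Uniformly in $I$ and $t_0\in I$,
$$\|D_{t_0}(u_1,u_2,u_3)\|_Z\lesssim\Theta:=\|u_1^\sharp u_2^\sharp u_3^\sharp\|_2+\sum\|G_{u_a}^\sharp u_b^\sharp u_c^\sharp\|_{6/5}\lesssim\prod_j\|u_j\|_X .$$

*Proof.* We may assume $I$ is compact. Take $\tau=|I|$. Since $|q_s|\lesssim\prod\mathcal Mu_j$,
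$$\|q_0\|_2+\tau^{-1/2}\|B\|_2+\|R\|_{L^1L^2}\lesssim\Theta.$$
For a test function $f$, Cauchy–Schwarz in $s$ gives
$$|\langle B_x,f\rangle|\lesssim\sum\iint gf\;gu_a\,\mathcal Mu_b\,\mathcal Mu_c,\qquad|\langle F,f\rangle|\lesssim\sum\iint gf\;gG_{u_a}\,\mathcal Mu_b\,\mathcal Mu_c .$$
Hence $\|B_x\|_2+\|F\|_{6/5}\lesssim\Theta$, uniformly in $\tau$.

Let $Q$ be $P_{\le K}$ or $P_{\le K}-P_{\le K'}$, and let $y=\|QB\|_{L^\infty L^2}$. The Gagliardo–Nirenberg inequality gives $\|QB\|_6\lesssim y^{2/3}\|QB_x\|_2^{1/3}$. The $L^2$ energy identity for (2.1), averaged over the initial time, therefore gives
$$y^2\lesssim\tau^{-1}\|QB\|_2^2+\|QB_x\|_2\|Qq_0\|_2+y\|QR\|_{L^1L^2}+y^{2/3}\|QB_x\|_2^{1/3}\|QF\|_{6/5}.$$
Thus $P_{\le K}B$ is Cauchy in $C(I;L^2)$ as $K\to\infty$, and $\|B\|_{L^\infty L^2}+\|B\|_6\lesssim\Theta$. Finally,
$$D_{t_0}(u_1,u_2,u_3)=B-e^{i(t-t_0)\Delta}B(t_0)+\mathcal D_{t_0}(R+F),\tag{2.2}$$
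and the Strichartz estimates finish the proof. ∎

By passing to the limit, we may also take $t_0=\pm\infty$. A *free wave* is a function $e^{it\Delta}f$ with $f\in L^2$.

**Lemma 2.2.**

(a) If a free wave $\psi$ is small in $L^6(I\times\mathbb R)$, then $u=\psi+D_{t_0}(u)$ has a solution with $\|u\|_X\le2\|\psi\|_6$. Here $t_0$ may be an infinite endpoint of $I$. Solutions of (1.1) are determined by their data. If $\|u\|_6$ is finite up to an endpoint, then $e^{-it\Delta}u(t)$ converges in $L^2$ there, so $u$ extends or scatters.

(b) (Stability.) For every $C_0$ there are $\varepsilon_0,C_1>0$ with the following property. Let $\psi$ be a free wave, let $t_0\in I$, and suppose
$$\|w\|_{X(I)}\le C_0,\qquad \varepsilon:=\|w-\psi-D_{t_0}(w)\|_{X(I)}\le\varepsilon_0.$$
Then the solution with $u(t_0)=\psi(t_0)$ exists on $I$, and $\|u-w\|_X+\|D_{t_0}(u)-D_{t_0}(w)\|_Z\le C_1\varepsilon$.

(c) Mass is conserved. If $\|u\|_6<\infty$ on $I$, then $H^\gamma$ regularity persists on $I$, with $\|u(t)\|_{H^\gamma}\le C(\gamma,\|u\|_6)\|u(t_0)\|_{H^\gamma}$. Continuity and the convergence in (a) then hold in $H^\gamma$.

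*Proof.* Part (a) follows from Proposition 2.1 by contraction and subdivision.

For (b), divide $I$ into $O_{C_0}(1)$ intervals on which $\|w\|_X\le\eta\ll1$. Let $d=D_{t_0}(u)-D_{t_0}(w)$, so that $\|u-w-d\|_X\le\varepsilon$. On such an interval, starting at $t_j$,
$$\|d\|_Z\lesssim\|d(t_j)\|_{L^2}+(\eta+\varepsilon+\|d\|_Z)^2(\varepsilon+\|d\|_Z).$$
A continuity argument, (a), and iteration over the intervals give (b).

For (c), work on an interval on which $\|u\|_X\le\eta(\gamma)\ll1$. There $\|u\|_Z\lesssim\|u(t_0)\|_{L^2}$. Since $P_{>8K}D_{t_0}(u_{\le K})=0$,
$$\|u_{>8K}\|_Z\lesssim\|u_{>8K}(t_0)\|_{L^2}+\eta^2\|u_{>K}\|_Z .$$
Multiply by $K^\gamma$, take the $\ell^2$ norm over $1\le K\le K_1$, absorb the last term, and let $K_1\to\infty$. This yields $\sum_{K\ge1}K^{2\gamma}\|u_{>K}\|_Z^2\lesssim\|u(t_0)\|_{H^\gamma}^2$, and the $H^\gamma$ claims follow by iteration.

For $H^2$ solutions, mass is conserved because $\int\bar u\,\partial_x(\bar u^3)\,dx=0$. The general case follows from (b). ∎

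Let $\mathcal L(m)$ be the supremum of $\|u\|_6$ over all solutions on compact intervals with $\|u(t)\|_{L^2}^2\le m$. Put $m_0=\sup\{m:\mathcal L(m)<\infty\}$, which is positive by (a). By Lemma 2.2, Theorem 1 follows once we show that $m_0=\infty$. **From now on we assume $m_0<\infty$.**

## 3. A minimal counterexample

**Lemma 3.1.** Let $\phi\in L^2$ and $t_n\to t_*\in[-\infty,\infty]$. Assume either that $\xi_n\equiv0$ and $\|\phi\|_{L^2}^2<m_0$, or that $|\xi_n|\to\infty$. Let $v_n$ be the solution that agrees with $\psi_n=\Gamma_{\xi_n}(e^{it\Delta}\phi)$ at time $t_n$.

Then $v_n$ is global for large $n$, and $\|v_n-\Gamma_{\xi_n}V\|_6\to0$ for some $V\in L^6(\mathbb R^2)$. If $\phi$ is small, then $\|V\|_6\lesssim\|\phi\|_{L^2}$.

*Proof.* In the first case, solve $V=e^{it\Delta}\phi+D_{t_*}(V)$ near $t_*$. The mass of $V$ is below $m_0$, so $V$ extends to a solution in $L^6(\mathbb R^2)$. Since $D_{t_*}(V)-D_{t_n}(V)\to0$ in $X$, stability applies.

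Now let $\xi=\xi_n$ with $|\xi|\to\infty$. By (D) and the local theory of the quintic NLS at $t_*$, there is $V\in L^6(\mathbb R^2)$ with
$$V=e^{it\Delta}\phi+\mathcal D_{t_*}\big(-\tfrac{3i}4|V|^4V\big).$$
Fix $0<\delta<1$. Choose Schwartz functions $\phi'(x)$ and $\Phi(t,x)$ with compact spectrum, which are $\delta$-close to $\phi$ in $L^2$ and to $-\frac{3i}4|V|^4V$ in $L^{6/5}$ respectively. Write $D=D_{t_n}$ and put
$$U=e^{it\Delta}\phi'+\mathcal D_{t_*}\Phi,\qquad w=\Gamma_\xi U,\qquad b=D(w).$$
Then $\|U-V\|_6\lesssim\delta$.

With $\delta$ fixed, the spectra of $w$ and $Lw$ lie within $O(1)$ of $\xi$. Hence $\|G_w\|_2\to0$ and $\|w^s\|_\infty\lesssim_\delta e^{-\xi^2s/2}$. We may therefore take $\tau=\infty$ in (2.1)–(2.2) for the triples $(w,w,w)$ and $(w,w,b)$. In both cases $R=0$ and $B=O(|\xi|^{-1})$ in $L^\infty L^2\cap L^6$. The terms of $F$ that contain $Lw$ tend to zero in $L^{6/5}$. Consequently $\|b\|_6\to0$, and in $L^6$,
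$$D(w,w,b)=\mathcal D_{t_n}F_0+o(1),\qquad F_0=i\int_0^\infty\partial_xe^{s\Delta}\big[(\bar w^s)^2\,\partial_x(w^3)^s\big]ds.$$

Substitute $s=s'/\xi^2$. On functions with spectrum within $O(1)$ of $k\xi$, where $k\in\{\pm1,3\}$, the operators $e^{s\Delta}$ and $\xi^{-1}\partial_x$ converge in $L^p$ operator norm to $e^{-k^2s'}$ and $ik$. Also $e^{s\Delta}$ has norm $O(e^{-s'/2})$ there. Dominated convergence gives, in $L^{6/5}$,
$$F_0=i\cdot i\cdot3i\int_0^\infty e^{-12s'}ds'\;|w|^4w+o(1)=-\tfrac i4|w|^4w+o(1).$$

Let $\tilde w=w+b$. Then $\|\tilde w\|_X\le\|U\|_6+\|U\|_6^3+o(1)$, and
$$\tilde w-\psi_n-D(\tilde w)=\big[w-\psi_n-3D(w,w,b)\big]-3D(w,b,b)-D(b,b,b).$$
The bracket is $O_V(\delta)+o(1)$ in $L^6$, and its $G$-component $G_w-3\bar w^2\bar b$ tends to zero in $L^2$. The last two terms tend to zero in $X$, because each term of the corresponding $\Theta$ contains a factor $b^\sharp$.

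Stability gives $\limsup_n\|v_n-\Gamma_{\xi_n}V\|_6\lesssim_V\delta$. Let $\delta\to0$. In both cases the bound for small $\phi$ comes from the small-data theory. ∎

**Proposition 3.2.** Let $u_n$ be solutions with $\limsup\|u_n(0)\|_{L^2}^2\le m_0$, whose $L^6$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity. Then, after scalings and spatial translations, a subsequence of $u_n(0)$ converges in $L^2$.

*Proof.* Apply (P) to $u_n(0)$. Suppose first that every profile satisfies $\|\phi^j\|_{L^2}^2<m_0$ or $|\xi_n^j|\to\infty$. Let $v_n^j$ be the solution that agrees with $T_n^j(e^{it\Delta}\phi^j)$ at $t=0$. Along a subsequence, Lemma 3.1 gives $v_n^j=T_n^jV^j+o(1)$ in $L^6$, with $\sum_j\|V^j\|_6^6<\infty$.

Put $w_n=\sum_{j\le l}v_n^j$. By (1.2), both $\|w_n\|_6^6$ and $\|G_{w_n}\|_2^2$ tend to $\sum_{j\le l}\|V^j\|_6^6$, which is bounded in $l$. Moreover,
$$w_n-e^{it\Delta}u_n(0)-D_0(w_n)=-e^{it\Delta}r_n^l-\sum_{a,b,c\text{ not all equal}}D_0(v_n^a,v_n^b,v_n^c).$$

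We claim that $\Theta\to0$ for each term of the last sum. By density and the boundedness of $\sharp$, we may replace $v_n^j$ by $T_n^j\chi^j$ and $G_{v_n^j}$ by $\overline{(T_n^j\chi^j)^3}$ in $\Theta$, where $\chi^j\in C_c^\infty(\mathbb R^2)$.

For $f\in C_c^\infty(\mathbb R)$ we have $(e^{i\xi x}f)^\sharp\lesssim_f\langle x\rangle^{-1}$, uniformly in $\xi$. Indeed, $g(e^{i\xi x}f)\lesssim\|\hat f\|_{L^1}$ everywhere, and the kernel of $\partial_xe^{s\Delta}$ has $L^2(ds)$ norm $c/|x|$. With $\Psi=C\mathbf 1_{|t|\le C}\langle x\rangle^{-1/3}\in L^6$, it follows that
$$(T_n^j\chi^j)^\sharp\le|T_n^j\Psi|,\qquad\big((T_n^j\chi^j)^3\big)^\sharp\le|T_n^j\Psi|^3.$$
The claim now follows from (1.2) and Hölder's inequality. Taking $l$ large and then $n$ large, stability bounds $\|u_n\|_6$. This is a contradiction.

So some profile $\phi$ has mass $m_0$ and $\xi_n\equiv0$. After scaling and translation, $u_n(0)=e^{it_n\Delta}\phi+o(1)$ in $L^2$. If $t_n\to\pm\infty$ along a subsequence, then $e^{it\Delta}u_n(0)\to0$ in $L^6(\{\pm t\ge0\})$, and Lemma 2.2(a) gives a contradiction. Hence $t_n$ is bounded, and the conclusion follows. ∎

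**Proposition 3.3.** There are a compact set $\mathcal K\subset\{\|f\|_{L^2}^2=m_0\}$, a solution $u$ on $[0,\infty)$, and continuous functions $0<\lambda(t)\le1$ and $y(t)$, such that
$$u(t,x)=\lambda(t)^{1/2}f_t\big(\lambda(t)(x-y(t))\big),\qquad f_t\in\mathcal K.\tag{3.1}$$
The half-line is the union of consecutive intervals $J_0,J_1,\dots$ with $\|u\|_{L^6(J_k\times\mathbb R)}=1$. With $\lambda_k=\max_{J_k}\lambda$,
$$\lambda(t)\sim\lambda_k,\qquad|J_k|\sim\lambda_k^{-2},\qquad|y(t)-y(t')|\lesssim\lambda_k^{-1}\qquad(t,t'\in J_k).\tag{3.2}$$

*Proof.* Let $\mathcal B$ be the set of data of mass $m_0$ whose maximal solution has infinite $L^6$ norm in both time directions. It is invariant under the flow and the symmetries.

Take solutions with masses tending to $m_0$ and $L^6$ norms tending to infinity, and place the time origin so as to bisect the norm. Proposition 3.2 and stability show that $\mathcal B\neq\emptyset$. They also show that $\mathcal B$ is closed, and compact modulo scaling and translation.

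For $f\in\mathcal B$, define $\lambda(f)$ and $y(f)$ by
$$\|e^{\lambda^{-2}\Delta}f\|_{L^2}^2=\frac{m_0}2,\qquad\int\arctan(\lambda(x-y))\,|f|^2dx=0.$$
By strict monotonicity these parameters are unique, continuous in $f$, and equivariant. So $\mathcal K=\{f\in\mathcal B:\lambda=1,\ y=0\}$ is compact, and (3.1) holds for every solution with datum in $\mathcal B$.

For $f\in\mathcal K$, let $T(f)$ be the time at which the forward $L^6$ norm of its solution $u_f$ reaches $1$. By stability, $T$ is continuous and positive, and $\{u_f(t):f\in\mathcal K,\ 0\le t\le T(f)\}$ is compact. Rescaling gives (3.2).

It remains to arrange $\lambda\le1$. Take any solution with datum in $\mathcal B$. If $\lambda$ is bounded for $t\ge0$, rescale. Otherwise choose $t_n$ with $\lambda(t_n)=\max_{[0,t_n]}\lambda\to\infty$. The $L^6$ norm on $[0,t_n]$ then tends to infinity. By stability, a limit point of $f_{t_n}$ generates a solution with $\lambda\le1$ for $t\le0$, and we apply the reflection. Finally, $|J_k|\gtrsim1$ shows that the solution is global forward in time. ∎

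We fix this solution. Constants may now depend on $m_0$ and $\mathcal K$. A *block* $J$ is a finite union of consecutive intervals $J_k$. Put
$$\mu(J)=\sum_{J_k\subset J}\lambda_k\sim\int_J\lambda(t)^3dt,\qquad\nu(J)=\max_J\lambda\le\mu(J).$$

## 4. A long-time Strichartz estimate

### 4.1 Local conservation laws

For a smooth function $v$, write $\rho=|v|^2$, $p=\operatorname{Im}(\bar vv_x)$ and $v^4=r+i\sigma$. Put
$$h=p-\tfrac12r,\qquad\mathsf j=2p-\tfrac32r,\qquad\mathsf k=2|v_x|^2+|v|^6-\tfrac12\rho_{xx}+\tfrac14\sigma_x .$$
If $Lv=\partial_x(\bar v^3+\bar{\mathfrak e})$, then
$$\begin{aligned}\rho_t+\mathsf j_x&=F_\rho:=2\operatorname{Re}(v\mathfrak e_x),\\ h_t+\mathsf k_x&=F_h:=\operatorname{Im}(v_x\mathfrak e_x-v\mathfrak e_{xx})-2\operatorname{Re}(\bar v^3\mathfrak e_x).\end{aligned}\tag{4.1}$$
For the second identity, note that when $\mathfrak e=0$,
$$p_t=\partial_x\big(\tfrac12\rho_{xx}-2|v_x|^2\big)-\tfrac34\sigma_{xx}+6\operatorname{Im}(v^2v_x^2),\qquad\tfrac12r_t=\partial_x|v|^6-\tfrac12\sigma_{xx}+6\operatorname{Im}(v^2v_x^2).$$

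### 4.2 Norms

Fix a block $J$. Put $W=\mathcal M(|u|^2)$ and
$$\|f\|_Y=\sup_{x_0\in\mathbb R}\|f(t,x+x_0)W(t,x)\|_2\lesssim\|f\|_6\|u\|_6^2 .$$
Convolution in $x$ with a finite measure is bounded on $Y$. If a kernel $\kappa$ has an even, radially decreasing majorant with integral $O(1)$, then $|\kappa*u|^2\lesssim W$ and $\mathcal M(|\kappa*u|^2)\lesssim W$. In particular $u$, $u_{\le K}$, $u_{>K}$ and their heat extensions are all $O(W^{1/2})$. Define
$$A(K)=\|u_{>K}\|_Y,\quad\ell(K)=\|u_{>K}\|_6,\quad m(K)=\|u_{>K}\|_{L^\infty L^2},\quad\mathcal A(K)=\sum_{M\le K}\frac MKA(M).$$
We write $A(K;J)$ and $\mathcal A(K;J)$ when the block matters. For $K'\ge K$,
$$A(K')\lesssim A(K),\qquad\mathcal A(K')\lesssim\mathcal A(K),\qquad\ell(K)^3+\|u^3-u_{\le K}^3\|_2\lesssim A(K).\tag{4.2}$$

Rescaling turns the values of these four quantities at $K$ into their values at $1$, and it divides $\mu$ and $\nu$ by $K$. In this section we use only (3.1) and (3.2), which are scale invariant.

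Set $v=u_{\le1}$ and $\mathfrak e=P_{\le1}(u^3)-v^3$, so that $Lv=\partial_x(\bar v^3+\bar{\mathfrak e})$. With $\underline u=u_{\le1/8}$ we have $P_{\le1}(\underline u^3)=\underline u^3$. Therefore
$$\mathfrak e=P_{\le1}\big[u_{>1/8}(u^2+u\underline u+\underline u^2)\big]-(P_{\le1}u_{>1/8})(v^2+v\underline u+\underline u^2).\tag{4.3}$$
We also have $\|P_Mu\|_Y\lesssim A(M/4)$ and $\|P_M(u^3)\|_2+\|P_{>M}(u^3)\|_2\lesssim A(M/16)$. Summing over $M\le1$ gives
$$\|\mathfrak e\|_2+\|v_x\|_Y+\|Lv\|_2\lesssim\mathcal A(1),\qquad\|(Lu)^s\|_2\lesssim(1+s^{-1/2})\mathcal A(1).\tag{4.4}$$
The functions $\mathfrak e$, $v_x$ and $Lv$ have bounded spectrum, so their $x$-derivatives obey the same bounds.

**Lemma 4.1.** If $z\in C(J;L^2)$ and $Lz=Z_1+Z_2$, then
$$\Big|\int_J\!\int z\,\mathfrak e\Big|\lesssim m(\tfrac18)\big(\|z\|_{L^\infty L^2}+\|Z_1\|_{L^1L^2}\big)+\mathcal A(1)\big(\|Z_2\|_2+\|z\|_Y\big).$$

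*Proof.* By (4.3), it suffices to bound $\iint f_0f_1f_2f_3$, where $f_0\in\{z,P_{\le1}z\}$, $f_1\in\{u_{>1/8},P_{\le1}u_{>1/8}\}$ and $f_2,f_3\in\{u,v,\underline u\}$. The function $\Lambda(t,s)=\int f_0^sf_1^sf_2^sf_3^s\,dx$ satisfies
$$\partial_t\Lambda=i\partial_s\Lambda+\sum_j\int(Lf_j)^s\prod_{l\ne j}f_l^s\,dx.$$
Hence
$$\Big|\iint f_0f_1f_2f_3\Big|\le\int_0^\infty\Big(2\sup_J|\Lambda(\cdot,s)|+\sum_j\Big\|(Lf_j)^s\prod_{l\ne j}f_l^s\Big\|_1\Big)ds.$$

The spectrum of $f_1$ avoids $(-\frac18,\frac18)$, and $\|u^s\|_\infty\lesssim s^{-1/4}$. So, for some $c>0$,
$$\|f_1^sf_2^sf_3^s\|_{L^\infty L^2}\lesssim e^{-cs}s^{-1/2}m(\tfrac18),\qquad\|f_1^sf_2^sf_3^s\|_2\lesssim e^{-cs}\mathcal A(1).$$
These bounds handle the boundary term and the term $j=0$.

For $j\ge1$, put $(Lf_j)^s$ in $L^2$ using (4.4), and bound the remaining product pointwise by $|f_0^s|W$. The factor with index $1$ supplies an additional $e^{-cs}$. Each such term is therefore $O\big(e^{-cs}(1+s^{-1/2})\mathcal A(1)\|z\|_Y\big)$, which is integrable in $s$. ∎

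### 4.3 One induction step

In this subsection we assume
$$\mathcal A(1)\le C_0,\qquad\nu(J)\text{ is sufficiently small.}\tag{H}$$
Constants may depend on $C_0$. The symbol $o(1)$ denotes a quantity that tends to zero with $\nu(J)$, uniformly for fixed $C_0$.

By (3.1), $\sup_J\int\min(1,\xi^2)|\hat u|^2d\xi=o(1)$. Using $\|f\|_{L^\infty}^2\lesssim\|f\|_{L^2}\|f_x\|_{L^2}$, we deduce
$$m(\tfrac18)+m(1)+\|v_x\|_{L^\infty L^2}+\|v\|_\infty+\sup_{t\in J}\int_0^\infty e^{-cs}\|u^s(t)\|_{L^\infty}^4ds=o(1).\tag{4.5}$$
Define $\|f\|_b=\sup_{x_0}\|f(t,x+x_0)v(t,x)\|_2$.

**Lemma 4.2.** $\|f\|_Y\lesssim o(1)\|f\|_b+\ell(1)^2\|f\|_6$.

*Proof.* We have $W\le2\mathcal M\rho+2\mathcal M(|u_{>1}|^2)$, where $\rho=|v|^2$. Hölder's inequality handles the second term.

Let $\kappa_K=K^{-1}\langle x/K\rangle^{-2}$. Since $\rho$ has bounded spectrum, $\mathcal M\rho\lesssim\sum_{K\ge1}\kappa_K*\rho$. Also
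$$\|f\,(\kappa_K*\rho)\|_2^2\lesssim\|\kappa_K*\rho\|_\infty\|f\|_b^2\lesssim\min(\|v\|_\infty^2,K^{-1})\|f\|_b^2,$$
and the same holds for translates of $f$. Finally, $\sum_{K\ge1}\min(\|v\|_\infty,K^{-1/2})=o(1)$. ∎

**Lemma 4.3.** Let $N\ge32$. Suppose that $w\in C(J;L^2)$ has spectrum in $[N/4,4N]$ or in $[-4N,-N/4]$, and that $Lw\in L^1L^2$. Then
$$N\|w\|_b^2\lesssim\mathcal E^2:=\|w\|_{L^\infty L^2}^2+\|w\,Lw\|_1 .$$

*Proof.* For $N\ge64$ we have $v=P_{\le1}u_{\le N/32}$. By (4.2) and rescaling, it therefore suffices to treat $N=32$.

Put $\mathsf a=\int_x^\infty|w|^2$, $p_w=\operatorname{Im}(\bar ww_x)$ and $\mathsf c=2\operatorname{Re}\int_x^\infty\bar wLw$. Then $\mathsf a_t=2p_w+\mathsf c$ and $\|\mathsf a\|_\infty+\|\mathsf c\|_{L^1L^\infty}\lesssim\mathcal E^2$. By (4.1),
$$\frac d{dt}\int\mathsf a\rho=2\int(p_w\rho-|w|^2p)+\int\Big(\tfrac32|w|^2r+\mathsf c\rho+2\operatorname{Re}\big[(|w|^2v-\mathsf av_x)\mathfrak e\big]\Big).$$
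The first integrand equals $\operatorname{Im}\big(\overline{w\bar v}\,\partial_x(w\bar v)\big)$, and $w\bar v$ has spectrum in $[6,\infty)$ or in $(-\infty,-6]$. So the first term has a fixed sign and modulus at least $12\|wv\|_{L^2_x}^2$. It absorbs the term containing $r$, because $\|v\|_\infty\le1$. Since $\|w\|_\infty+\|w_x\|_\infty\lesssim\mathcal E$, we obtain
$$\|wv\|_2^2\lesssim\mathcal E^2+\mathcal E\|w\|_b+\Big|\iint\mathsf av_x\mathfrak e\Big|.$$

Apply Lemma 4.1 with $z=\mathsf av_x$, $Z_1=\mathsf cv_x$ and
$$Z_2=\mathsf aLv_x+2p_wv_x+2i|w|^2v_{xx}+i(|w|^2)_xv_x .$$
We have $\|z\|_{L^\infty L^2}+\|z\|_Y+\|Z_1\|_{L^1L^2}\lesssim\mathcal E^2$. The functions $v_x$ and $v_{xx}$ are convolutions of $v$ with integrable kernels, so $\|Z_2\|_2\lesssim\mathcal E^2+\mathcal E\|w\|_b$.

The same argument applies to every translate of $w$. Thus $\|w\|_b^2\lesssim\mathcal E^2+\mathcal E\|w\|_b$. Since $J$ is compact, $\|w\|_b$ is finite, and the lemma follows. ∎

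**Proposition 4.4.** Assume (H), and put $S=m(1)+A(1)$. Then
$$\ell(16)\lesssim m(1)^{1/6}S^{5/6}+o(1)\ell(1),\tag{4.6}$$
$$A(16)\lesssim o(1)S+\ell(1)^2\ell(16),\tag{4.7}$$
$$m(16)\lesssim\inf_{t\in J}\|u_{>16}(t)\|_{L^2}+\big(o(1)+\ell(1)^2\big)S.\tag{4.8}$$
In particular, $A(16)=o(1)$.

*Proof.* In this proof $N\ge32$, the symbol $P_N$ stands for either the positive or the negative frequency half of the projection, and sums over $N$ include both halves. Apply $P_N$ to (2.1) and let $\tau\to\infty$. This gives $P_Nu=B_N+E_N$ and $LE_N=F_N$, where
$$B_N=-i\int_0^\infty\partial_xP_Ne^{s\Delta}(\bar u^s)^3\,ds,\qquad F_N=3i\int_0^\infty\partial_xP_Ne^{s\Delta}\big[(\bar u^s)^2\partial_x(u^3)^s\big]ds.$$
The kernel of $\partial_xP_Ne^{s\Delta}$ has $L^1$ norm $O(Ne^{-cN^2s})$. Cauchy–Schwarz with the weight $s^{1/2}$ shows that, for $\theta\geq0$,
$$\sum_N\Big(\int_0^\infty Ne^{-cN^2s}\theta(s)\,ds\Big)^2\lesssim\int_0^\infty e^{-cs}\theta(s)^2ds.\tag{4.9}$$
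In $B_N$ and $F_N$ we may subtract the same expressions formed from $v$, because their spectra lie in $[-10,10]$.

*Step 1: the terms $B_N$.* We have
$$|(u^s)^3-(v^s)^3|\lesssim|u_{>1}^s|\min\big(W,\|u^s(t)\|_{L^\infty}^2\big),\qquad\|u^s\|_\infty^2\lesssim s^{-1/2}.$$
Together with (4.5) and (4.9), this gives, for $q=2,6$,
$$N\|B_N\|_2+\|B_N\|_Y\lesssim A(1),\qquad\Big(\sum_N\|B_N(t)\|_{L^q}^2\Big)^{1/2}\le o(1)\|u_{>1}(t)\|_{L^q}.\tag{4.10}$$
Let $B=\sum B_N$ and $E=\sum E_N$, so that $u_{>16}=B+E$. The Littlewood–Paley inequality gives
$$\|B\|_6\le o(1)\ell(1),\qquad\|B\|_{L^\infty L^2}\le o(1)m(1),\qquad\sup_t\sum_N\|E_N(t)\|_{L^2}^2\lesssim m(1)^2.\tag{4.11}$$

*Step 2: the terms $F_N$.* The bound $|v(x+x')|+|v_x(x+x')|\lesssim\langle x'\rangle^{1/2}W(x)^{1/2}$ implies $|\partial_x(v^3)^s|\lesssim\langle s\rangle W^{3/2}$. Hence
$$\big|(\bar u^s)^2\partial_x(u^3)^s-(\bar v^s)^2\partial_x(v^3)^s\big|\lesssim W\Phi_s,\qquad\Phi_s:=|\partial_x(u^3-v^3)^s|+\langle s\rangle W|u_{>1}^s|.$$
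By Plancherel and (4.2), $\int_0^\infty e^{-cs}\|\Phi_s\|_2^2\,ds\lesssim A(1)^2$. Put $c_N=\int_0^\infty Ne^{-cN^2s}\|\Phi_s\|_2\,ds$. Then, for every $f$,
$$\|fF_N\|_1\lesssim c_N\|f\|_Y,\qquad\sum_Nc_N^2\lesssim A(1)^2,\tag{4.12}$$
where the second bound follows from (4.9).

*Step 3: duality.* Let $z$ have spectrum as in Lemma 4.3, with $\|z(t_1)\|_{L^2}+\|Lz\|_{L^{5/4}L^{10/9}}\le1$ for some $t_1\in J$. The Strichartz estimates bound $z$ in $L^\infty L^2\cap L^6\cap L^5L^{10}$, so $\|z\,Lz\|_1\lesssim1$. Lemmas 4.2 and 4.3 give
$$\|z\|_Y\lesssim\delta:=o(1)+\ell(1)^2\lesssim1.$$
Testing $F_N$ against such $z$ and using (4.12), we find that for every $t_0\in J$,
$$\|E_N-e^{i(t-t_0)\Delta}E_N(t_0)\|_{L^\infty L^2\cap L^5L^{10}}\lesssim\delta c_N .$$
Square-summing and using (4.11) gives (4.8), and also $\|E\|_{L^5L^{10}}\lesssim S$. Since $\|E\|_6\le\|E\|_{L^\infty L^2}^{1/6}\|E\|_{L^5L^{10}}^{5/6}$, we obtain (4.6).

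*Step 4: the $Y$ norm.* The function $F_N\in L^{6/5}$ has bounded spectrum, so it lies in $L^1L^2$. By (4.10), $\|E_N\|_Y\lesssim A(1)$. Lemma 4.3 and (4.12) then give $\|E_N\|_b\lesssim N^{-1/2}S$. Also $\|B_N\|_b\lesssim\|B_N\|_2\lesssim N^{-1}S$. Summing gives $\|u_{>16}\|_b\lesssim S$, and Lemma 4.2 gives (4.7).

The last assertion follows because $S+\ell(1)\lesssim1$ and $m(1)=o(1)$. ∎

### 4.4 The long-time estimate

**Proposition 4.5.** For all blocks $J$ and all $K$,
$$A(K;J)^2\lesssim1+\mu(J)/K.\tag{4.13}$$
Moreover, among pairs $(J,K)$ with $\mu(J)\le K$, we have $\mathcal A(K;J)\to0$ uniformly as $\nu(J)/K\to0$.

*Proof.* Fix a block $J^*$ and a small $\delta>0$. We prove the following by induction on $K$:

> $A(K;J)\le1$ for all blocks $J\subset J^*$ with $\mu(J)\le\delta K$.

This is vacuous for small $K$.

Suppose it holds at $M$. Any block $J\subset J^*$ splits greedily into $O(1+\mu(J)/(\delta M))$ blocks, each of which is a single $J_k$ or has $\mu\le\delta M$. Since $A(M;J_k)\lesssim1$ and $A^2$ is subadditive in the interval,
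$$A(M;J)^2\lesssim1+\mu(J)/(\delta M).\tag{4.14}$$

Now suppose the statement holds at all $M<K$, and let $\mu(J)\le\delta K$. Then (4.14) gives $\mathcal A(K/16;J)\le C_0$, with $C_0$ independent of $\delta$. Also $\nu(J)\le\delta K$. Proposition 4.4 at scale $K/16$ gives $A(K;J)\le1$, provided $\delta$ is small. The choice of $\delta$ does not depend on $J^*$. This closes the induction, and (4.14) gives (4.13).

For the last claim, rescale to $K=1$. Then $A(M)\lesssim M^{-1/2}$ for $M\le1$. For each fixed $M$, Proposition 4.4 at scale $M/16$ gives $A(M)\to0$ uniformly as $\nu(J)\to0$. The claim follows by dominated convergence. ∎

## 5. The Morawetz inequality

On $\mathbb R^{16}$, let $a(\mathbf x)$ be the distance from $\mathbf x$ to the line spanned by $\mathbf 1=(1,\dots,1)$. Subscripts on $a$ denote partial derivatives. The derivatives of order $k\le4$ are $O(a^{1-k})$ and have no singular part on the line, since the line has codimension $15$. Define
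$$\mathcal I(v)=\sum_{i=1}^{16}\int a_i(\mathbf x)\,h(x_i)\prod_{l\ne i}\rho(x_l)\,d\mathbf x .$$
For functions of bounded mass, the Gagliardo–Nirenberg inequality gives
$$|\mathcal I(v)|\lesssim\|h\|_{L^1}\lesssim\|v_x\|_{L^2}.\tag{5.1}$$
We also use the weights
$$\mathsf a(x_1)=16\int a_1\prod_{l\ge2}\rho(x_l),\qquad\mathsf b(x_1)=240\int a_2\,h(x_2)\prod_{l\ge3}\rho(x_l),$$
where the integration is over $x_2,\dots,x_{16}$.

**Proposition 5.1.** If $v\in C_tH^\infty_x$, $\mathfrak e\in L^2_tH^\infty_x$ and $Lv=\partial_x(\bar v^3+\bar{\mathfrak e})$, then
$$\frac d{dt}\mathcal I(v)\ge4\int\frac{\prod_l\rho(x_l)}{a^3}\,d\mathbf x+\int(\mathsf aF_h+\mathsf bF_\rho)\,dx.$$

*Proof.* By (4.1) and symmetry, the derivative equals the last term plus
$$\mathcal J=\sum_i\int a_{ii}\,\mathsf k(x_i)\prod_{l\ne i}\rho(x_l)+\sum_{i\ne j}\int a_{ij}\,h(x_i)\,\mathsf j(x_j)\prod_{l\ne i,j}\rho(x_l).$$

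*One-particle algebra.* Write $v=|v|\zeta$ with $|\zeta|=1$. Define real functions by $-iv_x\bar\zeta=\alpha-i\alpha'$ and $\bar v^3\bar\zeta=\beta-i\beta'$. Then
$$h=|v|(\alpha-\tfrac12\beta),\qquad\mathsf j=|v|(2\alpha-\tfrac32\beta),\qquad\sigma=|v|\beta',\qquad\alpha\beta+\alpha'\beta'=\tfrac14\sigma_x .$$
Consequently,
$$\begin{aligned}\mathsf k-(\alpha-\tfrac12\beta)(2\alpha-\tfrac32\beta)&=2\alpha'^2-\tfrac52\alpha'\beta'+\beta'^2+\tfrac14\beta^2+\tfrac78\sigma_x-\tfrac12\rho_{xx}\\&\ge\tfrac7{32}\beta'^2+\tfrac14\beta^2+\tfrac78\sigma_x-\tfrac12\rho_{xx}.\end{aligned}$$

Put $\mathcal U=\prod_l|v(x_l)|$ and $\alpha_i=\alpha(x_i)\prod_{l\ne i}|v(x_l)|$, and define $\beta_i$ and $\beta_i'$ likewise. Write $\boldsymbol\alpha=(\alpha_i)$ and $\boldsymbol\beta=(\beta_i)$. Let $a''\geq0$ be the Hessian form of $a$. Integration by parts gives
$$\begin{aligned}\mathcal J\ge\int\Big\{&2a''(\boldsymbol\alpha,\boldsymbol\alpha)-\tfrac52a''(\boldsymbol\alpha,\boldsymbol\beta)+\tfrac34a''(\boldsymbol\beta,\boldsymbol\beta)+\tfrac14\sum_ia_{ii}\beta_i^2\\&+\sum_i\Big(\tfrac7{32}a_{ii}\beta_i'^2-\tfrac78a_{iii}\beta_i'\,\mathcal U-\tfrac12a_{iiii}\,\mathcal U^2\Big)\Big\}d\mathbf x.\end{aligned}\tag{5.2}$$

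*Derivatives of the weight.* Let $\omega=\nabla a$, a unit vector orthogonal to $\mathbf 1$. Then $a''=Q/a$, where $Q$ is the orthogonal projection onto $\{\mathbf 1,\omega\}^\perp$. Put $q_i=Q_{ii}=\frac{15}{16}-\omega_i^2\in[0,1]$. Then $\sum q_i=14$, and
$$a_{ii}=\frac{q_i}a,\qquad a_{iii}=-\frac{3\omega_iq_i}{a^2},\qquad a_{iiii}=-\frac{3q_i(q_i-4\omega_i^2)}{a^3}.$$

*The first line of (5.2) is nonnegative.* Its first three terms sum to at least $-\frac1{32}|Q\boldsymbol\beta|^2/a$. At most one index has $q_i<\frac13$, because this forces $\omega_i^2>\frac12$. Separate that coordinate from the others, and note that $Q$ maps the $i$-th basis vector to a vector of length $q_i^{1/2}$. This gives
$$|Q\boldsymbol\beta|^2\le2\sum_{q_i\ge1/3}\beta_i^2+2\sum_{q_i<1/3}q_i\beta_i^2\le6\sum_iq_i\beta_i^2 .$$
Since $\frac6{32}<\frac14$, the claim follows.

*The second line of (5.2).* Minimizing over each $\beta_i'$ bounds it below by
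$$\frac{\mathcal U^2}{a^3}\sum_i\Big(\tfrac32q_i^2-6q_i\omega_i^2-\tfrac{63}8q_i\omega_i^2\Big)\ge\frac{\mathcal U^2}{a^3}\Big(\frac32\cdot\frac{14^2}{16}-\frac{111}8\Big)=\frac92\,\frac{\mathcal U^2}{a^3}.\qquad∎$$

**Proposition 5.2.** The solution of Proposition 3.3 satisfies $\int_0^\infty\lambda(t)^3dt<\infty$.

*Proof.* Suppose not. Since $\lambda\le1$, dyadic rescalings of long blocks give blocks $J$ with $\frac12<\mu(J)\le1$ and $\nu(J)\to0$. Take $v=u_{\le1}$ and $\mathfrak e$ as in Section 4. By Proposition 4.5, (H) holds and $\mathcal A(1)=o(1)$.

By (3.1) and (4.5), $v(t)$ has mass at least $m_0/2$ within distance $C/\lambda(t)$ of $y(t)$. Thus
$$\int a^{-3}\prod_l\rho(x_l)\,d\mathbf x\gtrsim\lambda(t)^3.\tag{5.3}$$
By (5.1) and (4.5), $\sup_J|\mathcal I(v)|=o(1)$. Proposition 5.1 will therefore give the contradiction $\mu(J)=o(1)$ once we prove
$$\int_J\!\int(\mathsf aF_h+\mathsf bF_\rho)=o(1).\tag{5.4}$$

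*Bounds on the weights.* Put $W_v=\mathcal M\rho$, so that $W_v\lesssim\min(1,W)$. We have $a\gtrsim\max_{i,l}|x_i-x_l|$, and
$$\iint\frac{\rho(x')\rho(x'')\,dx'dx''}{\max(|x-x'|,|x-x''|)}=2\int\frac{\rho(x')}{|x-x'|}\int_{|x''-x|\le|x'-x|}\rho(x'')\,dx''dx'\lesssim W_v(x).\tag{5.5}$$
So each factor $a^{-1}$, integrated against two of the densities $\rho$, costs $W_v$ evaluated at any chosen one of the other variables.

By Bernstein's inequality, $h$, $\mathsf j$ and $\mathsf k$ are bounded in $L^\infty L^1$, and $\|F_\rho(t)\|_{L^1}+\|F_h(t)\|_{L^1}\lesssim\|\mathfrak e(t)\|_{L^2}$. For time derivatives of the weights, use (4.1) and integrate the flux terms by parts. We find, for $\mathsf c\in\{\mathsf a,\mathsf b\}$,
$$|\mathsf c|\lesssim1,\qquad|\mathsf c_x|\lesssim W_v,\qquad|\mathsf c_{xx}|\lesssim W_v^2,\qquad|\mathsf c_t|\lesssim W_v+\|\mathfrak e(t)\|_{L^2}.\tag{5.6}$$

*The error terms.* After integration by parts, the left side of (5.4) is a linear combination of real and imaginary parts of $\iint z\mathfrak e$, where $z$ is one of
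$$\mathsf av_{xx},\quad\mathsf bv_x,\quad\mathsf a_xv_x,\quad\mathsf a_{xx}v,\quad\partial_x(\mathsf a\bar v^3),\quad\mathsf b_xv .$$

For the first two, (4.4) and (5.6) give $\|z\|_{L^\infty L^2}+\|z\|_Y+\|Lz\|_2\lesssim1$. Lemma 4.1 then gives $\iint z\mathfrak e=o(1)$.

For the other four it suffices to show $\|z\|_2\lesssim1$, because $\|\mathfrak e\|_2=o(1)$. We claim that
$$\|z\|_2\lesssim\|v_xW_v\|_2+\|W_v^{5/2}\|_2\lesssim\|v_x\|_Y+\|v\|_{10}^5 .$$
This follows directly from (5.6), except for $z=\mathsf b_xv$. In that case, Cauchy–Schwarz and $|h|\le|v|(|v_x|+|v|^3)$ give
$$|\mathsf b_x(x_1)|^2\lesssim\int a^{-2}\,(|v_x|^2+|v|^6)(x_2)\prod_{l\ge3}\rho(x_l).$$
Multiply by $\rho(x_1)$, integrate, and apply (5.5) twice at the point $x_2$. This proves the claim.

Finally, (4.2) and (4.13) give $\|P_Mu\|_6\lesssim M^{-1/6}$ for $M\le1$. Since $\|P_Mu\|_\infty\lesssim M^{1/2}$,
$$\|v\|_{10}\le\sum_{M\le1}\|P_Mu\|_6^{3/5}\|P_Mu\|_\infty^{2/5}\lesssim\sum_{M\le1}M^{1/10}\lesssim1.$$
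This proves (5.4). ∎

## 6. End of the proof

By Proposition 5.2, $\sum\lambda_k<\infty$, so $\lambda(t)\to0$ as $t\to\infty$. Put $\Lambda(t)=\int_t^\infty\lambda^3$. By (3.2), for $t\in J_k$,
$$\lambda(t)\lesssim\Lambda(t)\sim\sum_{k'\ge k}\lambda_{k'}.$$

**Step 1: regularity.** We show that $u\in C_tH^\infty_x$ and
$$\|u_{xx}(t)\|_{L^2}\lesssim\Lambda(t)^2.\tag{6.1}$$

Let $J=\bigcup_{k'\ge k}J_{k'}$, and rescale so that $\frac12<\mu(J)\le1$. The estimates of Section 4 pass to this infinite interval by monotone convergence.

By Proposition 4.5, hypothesis (H) holds at every large scale $K$ with a fixed $C_0$, and $\ell(K)\to0$ as $K\to\infty$. The infimum in (4.8) vanishes, because $\lambda(t)\to0$. Put $S(K)=m(K)+A(K)$ and $\Sigma=S+\ell$. Proposition 4.4 gives, as $K\to\infty$,
$$S(16K)\le o(1)\Sigma(K),\qquad\ell(16K)\le CS(K)+o(1)\ell(K).$$
Applying this twice gives $\Sigma(256K)\le o(1)\Sigma(K)$. Since $\Sigma(K)\lesssim1$ for $K\ge1$, it follows that $m(K)\lesssim_\gamma K^{-\gamma}$ for every $\gamma>0$. All these bounds are uniform in $k$. Undoing the scaling gives (6.1).

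**Step 2: self-similar behaviour.** We may now apply Proposition 5.1 to $v=u$ with $\mathfrak e=0$. By (5.1) and (6.1), $\mathcal I(u(t))\to0$ as $t\to\infty$. The lower bound (5.3) holds for $u$ as well. Integrating over $[t,\infty)$ gives
$$\Lambda(t)\lesssim\|u_x(t)\|_{L^2}.$$
On the other hand, for every $R>0$,
$$\|u_x(t)\|_{L^2}\lesssim R\lambda(t)+\|u_{>R\lambda(t)}(t)\|_{L^2}^{1/2}\|u_{xx}(t)\|_{L^2}^{1/2}.$$
By (3.1) and (6.1), the last term is an arbitrarily small multiple of $\Lambda(t)$ when $R$ is large. Therefore $\|u_x(t)\|_{L^2}\sim\Lambda(t)\sim\lambda(t)$.

Since $\Lambda'=-\lambda^3$, it follows that $(\Lambda^{-2})'\sim1$. Also, (3.2) gives $|y(t)|\lesssim1+\int_0^t\lambda$. Hence, for $t\ge1$ and with constants depending on $u$,
$$\lambda(t)\sim t^{-1/2},\qquad|y(t)|\lesssim t^{1/2},\qquad\|u_x(t)\|_{L^2}+\|u(t)\|_{L^6}^3\lesssim t^{-1/2}.\tag{6.2}$$

**Step 3: a virial contradiction.** Let $\chi_R(x)=R\arctan(x/R)$. Then $0<\chi_R'\le1$, $|\chi_R''|\le\chi_R'/R$ and $|\chi_R'''|\lesssim R^{-2}$. Form the densities of Section 4.1 with $v=u$.

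By (4.1) and (6.2),
$$\frac d{dt}\|\chi_Ru\|_{L^2}^2=2\int\chi_R\chi_R'\,\mathsf j\lesssim t^{-1/2}\|\chi_Ru\|_{L^2}.$$
Dominated convergence gives $\|\chi_Ru(1)\|_{L^2}=o(R)$ as $R\to\infty$. Hence $\|\chi_Ru(t)\|_{L^2}\le o(R)+Ct^{1/2}$. The virial $\mathcal V(t)=\int\chi_Rh\,dx$ therefore satisfies
$$|\mathcal V(t)|\lesssim t^{-1/2}\|\chi_Ru(t)\|_{L^2}\le C+o(R)\,t^{-1/2}\qquad(t\ge1).\tag{6.3}$$

Again by (4.1),
$$\mathcal V'=\int\Big(\chi_R'(2|u_x|^2+|u|^6)-\tfrac12\chi_R'''\rho-\tfrac14\chi_R''\sigma\Big)\ge\frac12\int\chi_R'|u|^6-CR^{-2}.$$
For $1\le t\le R^2$, (3.1) and (6.2) place half of the mass in $\{|x|\le Ct^{1/2}\}$, where $\chi_R'\gtrsim1$. By Hölder's inequality,
$$\mathcal V'(t)\ge c/t-CR^{-2}.$$

Fix $0<\eta<1$, integrate over $[\eta R^2,R^2]$, use (6.3), and let $R\to\infty$. We obtain
$$c\log(1/\eta)\le C,$$
with $c>0$ and $C$ independent of $\eta$. This is false for small $\eta$.

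Hence $m_0=\infty$, and Theorem 1 follows from Lemma 2.2. ∎
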